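\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{\mathrm{loc}}
\def\avint{\mathop{\,\rlap{--}\!\!\int}\nolimits}

\title[Reshetnyak's theorem on metric manifolds]{Reshetnyak's theorem for mappings between metric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the theory of quasiregular and BLD mappings between metric manifolds, openness and discreteness are usually part of the definition. We prove that they can be omitted. A non-constant sense-preserving quasiregular mapping between Ahlfors $Q$-regular manifolds with a Poincar\'e inequality is open and discrete, provided the domain is linearly locally contractible. No differentiable structure is used, $Q$ may exceed the topological dimension, and the distortion need only belong to $L^p$ with $p>Q-1$. For BLD mappings the domain can be any length manifold whose Hausdorff measure is locally finite and has full support.
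\end{abstract}

\maketitle

\section{Introduction}

A non-constant quasiregular mapping of a Euclidean domain is open and discrete. This theorem of Reshetnyak \cite{Re} underlies the geometric theory of such mappings, including the theory of mappings of bounded length distortion (BLD) of Martio and V\"ais\"al\"a \cite{MV}. Haj{\l}asz and Malekzadeh \cite{HM} showed that openness and discreteness can be deleted from the geometric definition of a BLD mapping. They pointed out that their result is confined to Euclidean spaces, whereas that definition is also the starting point of a theory on metric manifolds. We prove the theorems of Reshetnyak and of Haj{\l}asz and Malekzadeh when both the domain and the target are metric manifolds.

\medskip
\noindent{\bf The spaces.}
Fix $n\geq2$ and $Q\geq n$. A \emph{metric manifold} is a metric space that is a connected oriented topological $n$-manifold without boundary. We equip it with the Hausdorff measure $|A|=\HH^Q(A)$. It is a \emph{$Q$-regular PI manifold} if it is complete and, for all balls $B$ of radius $r$ less than the diameter of the space,
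$$
C^{-1}r^Q\leq|B|\leq Cr^Q
\qquad\text{and}\qquad
\avint_B|u-u_B|\leq Cr\avint_{CB}g
$$
whenever $u$ is continuous and $g$ is an upper gradient of $u$ in $CB$. A space $X$ is \emph{linearly locally contractible} if there is $\Lambda\geq1$ such that every ball $B$ of radius less than $\diam X/\Lambda$ contracts to a point in $\Lambda B$.

Let $X,Y$ be metric manifolds and let $\Omega\subset X$ be a domain. A continuous mapping $f:\Omega\to Y$ is \emph{sense-preserving} if $\deg(f,U,y)>0$ for all open $U\Subset\Omega$ and all $y\in f(U)\setminus f(\partial U)$. It has \emph{positive degree at $x$} if $x$ has arbitrarily small neighborhoods $U$ with $f(x)\notin f(\partial U)$ and $\deg(f,U,f(x))>0$. It is \emph{discrete} if its fibers are discrete sets.

\medskip
\noindent{\bf Analytic definition.}
Let $f$ be a sense-preserving mapping in the Sobolev class $N^{1,Q}_{\loc}(\Omega,Y)$, with minimal weak upper gradient $\rho$; see \cite{HKST}. It has \emph{distortion $K:\Omega\to[1,\infty)$} if
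\begin{equation}\label{dist}
\rho(x)^Q\leq K(x)J_f(x)\quad\text{a.e.},
\qquad\text{where}\quad
J_f(x)=\limsup_{r\to0}\frac{|f(B(x,r))|}{|B(x,r)|}.
\end{equation}
It is \emph{quasiregular} if $K$ can be taken constant.

\medskip
\noindent{\bf Geometric definition.}
A mapping $f:\Omega\to Y$ is \emph{$M$-BLD} if it is open, discrete and sense-preserving, and every curve $\gamma$ in $\Omega$ satisfies
\begin{equation}\label{bld}
M^{-1}\ell(\gamma)\leq\ell(f\circ\gamma)\leq M\ell(\gamma).
\end{equation}

Let us recall what is known outside the Euclidean setting. Heinonen and Rickman \cite{HR} proved Reshetnyak's theorem for BLD mappings into $\R^n$. Their domain is an $n$-regular, rectifiable, linearly locally contractible generalized manifold that admits local bi-Lipschitz embeddings into a Euclidean space. Kirsil\"a \cite{Ki} treated quasiregular mappings from such spaces into $\R^n$; see also \cite{Z}. Meier and Rajala \cite{MR} proved a version for sense-preserving mappings from any metric surface of locally finite area into $\R^2$. Vodopyanov \cite{Vo} treated two-step Carnot groups. In all these results the target has a linear or a group structure. For more general targets, as in \cite{OR,GW,G}, openness and discreteness have to our knowledge always been assumed.

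The following is the main result of the paper.

\begin{theorem}\label{main}
Let $X$ and $Y$ be $Q$-regular PI manifolds, let $X$ be linearly locally contractible, and let $\Omega\subset X$ be a domain. If a non-constant sense-preserving mapping $f\in N^{1,Q}_{\loc}(\Omega,Y)$ has distortion $K\in L^p_{\loc}(\Omega)$ for some $p>Q-1$, then $f$ is open and discrete. In particular, this holds for every non-constant quasiregular mapping.
\end{theorem}

For BLD mappings much less is needed from the domain, and the orientation condition can be imposed almost everywhere.

\begin{theorem}\label{BLD}
Let $X$ be a metric manifold that is a length space, and suppose that $\HH^Q$ is locally finite on $X$ and positive on non-empty open sets. Let $Y$ be a $Q$-regular PI manifold and let $\Omega\subset X$ be a domain. A continuous mapping $f:\Omega\to Y$ is $M$-BLD if and only if it satisfies \eqref{bld} for all rectifiable curves and has positive degree at almost every point.
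\end{theorem}

In contrast with Theorem~\ref{BLD}, and with the two-dimensional theory of \cite{MR}, finiteness of the measure of $X$ is not enough in Theorem~\ref{main}.

\begin{theorem}\label{example}
Let $Q=n\geq3$. There are a linearly locally contractible metric manifold $X$ with $\HH^n(X)<\infty$ and a non-constant Lipschitz quasiregular mapping $f:X\to\R^n$ that has a fiber of dimension $n-2$.
\end{theorem}

\begin{remark}
By a theorem of Semmes \cite{Se}, complete Ahlfors $n$-regular linearly locally contractible metric manifolds satisfy the Poincar\'e inequality. So Theorem~\ref{main} applies to mappings between any two of them, without an embeddability assumption. It also applies when $Q>n$, for instance to closed oriented equiregular sub-Riemannian manifolds, and the two spaces need not be locally alike.
\end{remark}

\begin{remark}
In $\R^n$, a continuous $W^{1,n}_{\loc}$ mapping with $|Df|^n\leq K\det Df$ is sense-preserving by the degree formula. There Theorem~\ref{main} is due to Manfredi and Villamor \cite{MaVi}, and the condition $p>n-1$ is sharp for $n\geq3$ by \cite{HeRa}. Also, for a mapping of $\R^n$ satisfying \eqref{bld}, \cite[Theorem~1.1]{HM} shows that $\det Df\geq0$ a.e.\ is equivalent to positive degree a.e. Thus Theorem~\ref{BLD} extends the main theorem of \cite{HM}.
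\end{remark}

\begin{remark}
The Jacobian in \eqref{dist} has no sign, so some orientation condition is necessary; consider a folding map. In Theorem~\ref{main} we assume it in the topological form, as in \cite{MR}. We do not know whether linear local contractibility can be dropped there, or whether the weaker $Q$-Poincar\'e inequality suffices in the target.
\end{remark}

The classical proof uses differential forms and the $n$-harmonic function $\log|y|$, and neither is available here. We work instead with a weighted counting function $w(y)$, the sum of a cutoff function over the fiber $f^{-1}(y)$. Along a curve in $Y$, the function $w$ changes by at most a multiple of the length of the preimage of the curve. The point is to prove this before $f$ is known to be discrete, and hence without lifting paths. It rests on the fact that the local index equals one almost everywhere. Averaging over curves then shows that $w$ grows too slowly near a point for its fiber to contain a continuum.

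Some ingredients have Euclidean ancestors. Estimates for averaged counting functions are familiar from value distribution theory \cite{Ri}, and the final capacity argument is modeled on \cite{MaVi,OZ}. Lemmas~\ref{cap} and~\ref{osc} follow the methods of \cite{HK}. Linear local contractibility was used to exclude branching of open and discrete mappings in \cite{GW}.

We write $dx$ and $dy$ for integration with respect to $\HH^Q$, and $u_B=\avint_Bu$ for the average of $u$ over $B$. Closed balls are denoted by $\overline B$. The constants $C$ and $c$ may change from line to line, but they never depend on the scale. A ball in $\Omega$ is \emph{small} if its radius is below a bound that is locally uniform in its center. All the enlargements of small balls that we use are compactly contained in $\Omega$.

\section{Degree and pencils of curves}

The degree $\deg(f,U,y)$ is additive in $U$, is locally constant in $y\notin f(\partial U)$, and vanishes for $y\notin f(U)$; see \cite{Ri,HR}. If $x$ is isolated in its fiber, its \emph{index} is $i(x)=\deg(f,U,f(x))$, where $U$ is a small neighborhood of $x$. Part (b) of the next lemma goes back to Titus and Young \cite{TY}.

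\begin{lemma}\label{deg}
Let $f:\Omega\to Y$ be sense-preserving.
\begin{itemize}
\item[(a)] If $V\subset Y$ is a domain and $U\Subset\Omega$ is a component of $f^{-1}(V)$, then $f(U)=V$.
\item[(b)] If $x$ lies on no non-degenerate continuum in its fiber, then $x$ is isolated in the fiber and $i(x)\geq1$. Moreover, $f$ maps neighborhoods of $x$ onto neighborhoods of $f(x)$.
\item[(c)] Let $\overline B(x_0,r)\subset\Omega$ be compact and let $x\in B(x_0,r)$. If a continuum $\gamma\subset Y$ contains $f(x)$ and is not contained in $f(\overline B(x_0,r))$, then some continuum in $\overline B(x_0,r)\cap f^{-1}(\gamma)$ joins $x$ to a point at distance $r$ from $x_0$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a), $V$ misses $f(\partial U)$, so the degree is constant and positive on $V$.

For the other parts, recall that in a compact metric space each component is the intersection of the open and closed sets containing it. In (b) this gives arbitrarily small neighborhoods $U$ of $x$ with $f(x)\notin f(\partial U)$. Their images contain a neighborhood of $f(x)$, because the degree is positive. If $U\cap f^{-1}(f(x))$ is split into disjoint non-empty compact sets, each of them contributes at least $1$ to $\deg(f,U,f(x))$. So this set has finitely many components, and $\{x\}$ is one of them.

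If (c) fails, there is an open set $U\subset B(x_0,r)$ with $x\in U$ and $f(\partial U)\cap\gamma=\emptyset$. The degree is then constant on $\gamma$. But it is positive at $f(x)$ and zero at some other point of $\gamma$.
\end{proof}

From now until the end of Section~\ref{proofBLD}, $Y$ is a $Q$-regular PI manifold. We use the Poincar\'e inequality in $Y$ only through the existence of Semmes pencils, proved in \cite{FO,DEKS}. Namely, there is $\lambda\geq1$ with the following property. For distinct $y,y'\in Y$ there is a probability measure $\alpha_{y,y'}$ on the rectifiable curves that join $y$ to $y'$ in $B(y,\lambda d(y,y'))$, such that
\begin{equation}\label{pencil}
\int\!\!\int_\gamma g\,d\HH^1\,d\alpha_{y,y'}(\gamma)
\leq C\int_{B(y,\lambda d(y,y'))}g(z)\big(d(z,y)^{1-Q}+d(z,y')^{1-Q}\big)\,dz
\end{equation}
for all Borel functions $g\geq0$. Here we identify a curve with its image.

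For a ball $B\subset Y$ of radius $R\leq r_0:=\min\{1,\diam Y/8\}$ and a non-negative function $F$ of curves, put
$$
\E_BF=\avint_B\avint_B\int F(\gamma)\,d\alpha_{y,y'}(\gamma)\,dy\,dy'.
$$
These are upper integrals, so no measurability is required, and the monotone convergence theorem and Fatou's lemma hold for $\E_B$. All the curves involved lie in $3\lambda B$. Integrating \eqref{pencil} gives
\begin{equation}\label{EB}
\E_B\Big(\int_\gamma g\,d\HH^1\Big)\leq CR^{1-Q}\int_Yg\,dy .
\end{equation}

\begin{lemma}\label{escape}
There is $c_0>0$ such that, whenever $0<s=d(y,z)<r_0$, some continuum disjoint from $B(y,c_0s)$ joins $z$ to a point outside $B(y,r_0)$.
\end{lemma}

\begin{proof}
Choose points $z_0=z,z_1,\dots,z_m$ with $d(y,z_k)=2^ks$, where $m$ is the first integer with $2^ms\geq r_0$. Let $t=2^ks$ and $c_0<1/4$. By \eqref{pencil}, the $\alpha_{z_k,z_{k+1}}$-average of $\HH^1(\gamma\cap B(y,2c_0t))$ is at most $Cc_0^Qt$. For a curve that meets $B(y,c_0t)$ this length is at least $c_0t$. So if $c_0$ is small, some curve joins $z_k$ to $z_{k+1}$ outside $B(y,c_0t)$. Take the union of these curves.
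\end{proof}

\section{Proof of Theorem~\ref{main}}

Let $X$, $Y$ and $f$ be as in the theorem. We may assume that $p<\infty$.

\subsection*{Step 1. Oscillation}

\begin{lemma}\label{cap}
Let $Q-1<q\leq Q$, let $B\subset\Omega$ be a small ball of radius $r$, and let $E\subset\overline B$ be a continuum with $\diam E\geq r/2$. If $u\in N^{1,Q}_{\loc}(\Omega)$ is continuous and has a weak upper gradient $g$, then
$$
\min_E|u-u_B|\leq Cr\Big(\avint_{CB}g^q\Big)^{1/q}.
$$
\end{lemma}

\begin{proof}
Let $m$ be the minimum, let $r_k=2^{1-k}r$ for $k\geq0$, and let $\theta=1-(Q-1)/q>0$. For $x\in E$, telescoping the Poincar\'e inequality gives
$$
m\leq C\sum_kr_k\Big(\avint_{B(x,Cr_k)}g^q\Big)^{1/q}.
$$
Since $\sum_k(r_k/r)^\theta\leq C$, some term of the sum is at least $cm(r_k/r)^\theta$. This means that $\int_{B(x,Cr_k)}g^q\geq cm^qr^{Q-1-q}r_k$. By the $5r$-covering lemma, there are disjoint balls of this kind whose fivefold enlargements cover $E$. Their radii add up to at least $cr$, so $\int_{CB}g^q\geq cm^qr^{Q-q}$.
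\end{proof}

\begin{lemma}\label{osc}
For every small ball $B\subset\Omega$ of radius $r$,
$$
\diam f(B)\leq Cr\Big(\avint_{CB}\rho^Q\Big)^{1/Q}.
$$
\end{lemma}

\begin{proof}
Let $s=\diam f(B)>0$, and write $I=r(\avint_{CB}\rho^Q)^{1/Q}$. Cover $f(B)$ by a bounded number of balls of radius $c_0s/8$ centered in $f(B)$. The preimage of one of them, say $B(y,c_0s/8)$, meets $B$ in a set of measure at least $c|B|$. The function $u=d(f(\cdot),y)$ has the weak upper gradient $\rho$, so the Poincar\'e inequality gives $u_{2B}\leq c_0s/8+CI$.

There is $x\in B$ with $u(x)\geq s/3$. Since $B$ is small, $f(2\overline B)\subset B(y,r_0)$. Lemmas~\ref{escape} and~\ref{deg}(c) give a continuum in $2\overline B$, of diameter at least $r$, on which $u\geq c_0s/3$. By Lemma~\ref{cap}, $c_0s/3\leq u_{2B}+CI$. Hence $s\leq CI$.
\end{proof}

\subsection*{Step 2. Preimages of points and of curves}

For Borel sets $A\subset\Omega$, let
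$$
\nu(A)=\int_Y\#\big(A\cap f^{-1}(y)\big)\,dy .
$$
This is a Borel measure \cite[2.10.10]{Fe}.

\begin{lemma}\label{coarea}
We have $d\nu=j\,dx$, where $J_f\leq j\leq C\rho^Q$ a.e. Moreover, for every ball $B\subset Y$ of radius $R\leq r_0$ and every Borel function $h\geq0$ on $\Omega$,
\begin{equation}\label{co}
\E_B\Big(\int_{f^{-1}(\gamma)}h\,d\HH^1\Big)\leq CR^{1-Q}\int_{f^{-1}(3\lambda B)}h\rho^{Q-1}\,dx .
\end{equation}
\end{lemma}

\begin{proof}
First let $h\geq0$ be continuous with compact support. For small $r$, take a maximal $r$-separated set $\{x_k\}$ in $\supp h$, and put
$$
B_k=B(x_k,r),\qquad h_k=\sup_{B_k}h,\qquad s_k=r^2+\diam f(B_k).
$$
By Lemma~\ref{osc}, $s_k\leq Cr\rho_r(x)$ for all $x\in B_k$, where
$$
\rho_r(x)=r+\Big(\avint_{B(x,Cr)}\rho^Q\Big)^{1/Q}.
$$
The balls $B_k$ have bounded overlap, and $\rho_r\to\rho$ in $L^Q_{\loc}$ as $r\to0$. Therefore
\begin{equation}\label{sum}
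\limsup_{r\to0}\sum_kh_k\,r^{Q-a}s_k^a\leq C\int_\Omega h\rho^a\,dx
\qquad\text{for $a=Q$ and $a=Q-1$.}
\end{equation}

For every $y\in Y$,
$$
\sum_{x\in f^{-1}(y)}h(x)\leq\liminf_{r\to0}\sum_kh_k\,\chi_{B(f(x_k),s_k)}(y).
$$
Fatou's lemma and \eqref{sum} give $\int h\,d\nu\leq C\int h\rho^Q\,dx$. So $\nu$ has a density $j\leq C\rho^Q$. Since $|f(A)|\leq\nu(A)$, we have $J_f\leq j$ at the Lebesgue points of $j$.

Now fix a non-degenerate curve $\gamma$ in $Y$, and let $r$ be small. If $f(B_k)$ meets $\gamma$, then $\HH^1(\gamma\cap B(f(x_k),3s_k))\geq s_k$. Hence, by the definition of $\HH^1$,
$$
\int_{f^{-1}(\gamma)}h\,d\HH^1
\leq\liminf_{r\to0}\sum_{k:\,f(B_k)\cap\gamma\neq\emptyset}2rh_k
\leq\liminf_{r\to0}\int_\gamma g_r\,d\HH^1,
$$
where
$$
g_r=\sum_k\frac{2rh_k}{s_k}\,\chi_{B(f(x_k),3s_k)} .
$$
We have $\int_Yg_r\,dy\leq C\sum_kh_krs_k^{Q-1}$. So Fatou's lemma, \eqref{EB} and \eqref{sum} prove \eqref{co} with the integral on the right taken over $\Omega$.

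This inequality extends to lower semicontinuous $h$ by monotone convergence. It then extends to Borel $h$ by approximation from above, since $\rho^{Q-1}dx$ is a Radon measure. Applying it to $h\chi_{f^{-1}(3\lambda B)}$ gives \eqref{co}.
\end{proof}

By \eqref{dist} and the lemma,
\begin{equation}\label{Kj}
\rho^Q\leq Kj\quad\text{a.e. in $\Omega$.}
\end{equation}
If $S\subset Y$ is a null set, then $j=0$ a.e.\ on $f^{-1}(S)$. Since $\nu$ is locally finite, almost every fiber of $f$ is discrete. It follows that almost every point of $\{j>0\}$ is isolated in its fiber.

\subsection*{Step 3. The index}

This is the only step that uses linear local contractibility.

\begin{lemma}\label{smallfibers}
There is $\delta=\delta(n,\Lambda)>0$ such that if $B=B(x_0,r)\subset\Omega$ is a small ball and all fibers of $f|_{\overline B}$ have diameter less than $\delta r$, then $\deg(f,B,f(x_0))=1$.
\end{lemma}

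\begin{proof}
The compact set $T=f(\overline B)$ has covering dimension at most $n$. So it has a finite open cover $\{W_k\}$ of multiplicity at most $n+1$ with $\diam(\overline B\cap f^{-1}(W_k))<\delta r$. Send the $k$th vertex of the nerve to a point of $\overline B\cap f^{-1}(W_k)$. Adjacent vertices go to points at distance less than $2\delta r$. Using linear local contractibility, extend this map over the nerve one skeleton at a time, so that every simplex has an image of diameter at most $C\delta r$. Composing with a partition of unity, we obtain a continuous map $g:T\to X$ with
$$
d(g(f(x)),x)\leq C\delta r\qquad\text{for all $x\in\overline B$.}
$$

Since $X$ is an absolute neighborhood retract, $g\circ f$ and the inclusion of $\overline B$ are homotopic, by arbitrarily small homotopies, to maps that factor through the $n$-dimensional nerve of one fine cover of $\overline B$. The same induction, applied to the product of this nerve with $[0,1]$, now joins $g\circ f$ to the inclusion by a homotopy that moves points by at most $C\delta r$. For small $\delta$ we get $\deg(g\circ f,B,x_0)=1$.

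Let $V$ be the component of $Y\setminus f(\partial B)$ that contains $f(x_0)$. Then $V\subset T$, because the degree of $f$ is positive on $V$. The set $g^{-1}(x_0)$ lies in $f(\overline B(x_0,C\delta r))$. For small $\delta$ the ball $\overline B(x_0,C\delta r)$ is contained in a connected subset of $B(x_0,r/2)$. The image of this subset misses $f(\partial B)$, because the fibers are small. Thus $g^{-1}(x_0)\subset V$, and the product formula for the degree gives
$$
1=\deg(f,B,f(x_0))\,\deg(g,V,x_0).
$$
The first factor is a positive integer, so it equals $1$.
\end{proof}

\begin{lemma}\label{index}
At almost every point of $\{j>0\}$ the index is defined and equals $1$.
\end{lemma}

\begin{proof}
The points $x$ that are the only point of their fiber in $B(x,1/k)$ form a Borel set, and $f$ is injective on each part of it of diameter less than $1/k$. So almost all of $\{j>0\}$ is covered by countably many Borel sets $E$ on which $f$ is injective and whose points are isolated in their fibers. Let $x_0\in E$ be a density point of such a set and a Lebesgue point of $j$ and of $\rho^Q$, with $j(x_0)>0$. We show that $i(x_0)=1$.

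In this proof constants may depend on $x_0$, but not on $\varepsilon$ or $r$. Fix a small $\varepsilon>0$, let $r\to0$, and write $B=B(x_0,r)$. By Lemma~\ref{osc} and the choice of $x_0$, there is a constant $L$ such that, for small $r$,
\begin{equation}\label{lip}
\diam f(B(x,\varepsilon r))\leq L\varepsilon r\qquad\text{for all $x\in2B$.}
\end{equation}
The choice of $x_0$ also gives, uniformly in Borel sets $S\subset Y$,
\begin{equation}\label{meas}
\nu(3B\setminus E)=o(r^Q),\qquad
|3B\cap f^{-1}(S)|\leq C|S|+o(r^Q).
\end{equation}
For the second estimate, note that $\nu(A)=|f(A)|$ for $A\subset E$, and that the set $3B\setminus(E\cap\{j\geq j(x_0)/2\})$ has measure $o(r^Q)$.

Let $y\in f(\overline B)$, and let $V$ be the component of $B(y,\varepsilon r)$ that contains $y$. It contains $B(y,\varepsilon r/\lambda)$, so $|V|\geq c(\varepsilon r)^Q$. Suppose that $2B\cap f^{-1}(V)$ contains $m$ points at mutual distances at least $2\varepsilon r$. The balls of radius $\varepsilon r$ around them are disjoint, and by \eqref{lip} they are mapped into $B(y,(L+1)\varepsilon r)$. By \eqref{meas}, $m\leq m_0$ for small $r$, where $m_0$ does not depend on $\varepsilon$. Hence every connected subset of $2B\cap f^{-1}(V)$ has diameter at most $2m_0\varepsilon r$.

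Take $\varepsilon$ so small that $2m_0\varepsilon<\min\{\delta,1/2\}$. Then a path in $f^{-1}(V)$ that starts in $\overline B$ cannot leave $2B$. So every component of $f^{-1}(V)$ that meets $\overline B$ lies in $2B$ and has diameter less than $\delta r$. By Lemma~\ref{deg}(a), it is mapped onto $V$.

If there were two such components, every point of $V$ would have a preimage in $3B\setminus E$. This would give $c(\varepsilon r)^Q\leq|V|\leq\nu(3B\setminus E)=o(r^Q)$, which is false for small $r$. So all fibers of $f|_{\overline B}$ have diameter less than $\delta r$. By Lemma~\ref{smallfibers}, $1\leq i(x_0)\leq\deg(f,B,f(x_0))=1$.
\end{proof}

Fix a Borel set $Z\subset\Omega$ such that $j=0$ a.e.\ on $Z$, and every point outside $Z$ is isolated in its fiber and has index $1$. Then $|f(Z)|=0$. By \eqref{Kj}, $\rho=0$ a.e.\ on $Z$.

\subsection*{Step 4. The counting function}

Let $\eta:\Omega\to[0,1]$ be Lipschitz with compact support. From now on constants may depend on $\eta$. Put
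$$
w(y)=\sum_{x\in f^{-1}(y)}\eta(x)^Q,
\qquad\text{so that}\qquad
\int_Sw\,dy=\int_{f^{-1}(S)}\eta^Qj\,dx .
$$

\begin{lemma}\label{poinc}
For every ball $B\subset Y$ of radius $R\leq r_0$,
$$
\avint_B\avint_B|w(y)-w(y')|\,dy\,dy'\leq CR^{1-Q}\int_{f^{-1}(3\lambda B)}(\eta\rho)^{Q-1}\,dx .
$$
\end{lemma}

\begin{proof}
We first prove a topological estimate. Let $U\Subset\Omega$ be open, and let $\sigma\subset Y$ be an arc with endpoints $y,y'\notin f(\partial U)$. Suppose that $F=\partial U\cap f^{-1}(\sigma)$ is finite and disjoint from $Z$. We claim that
\begin{equation}\label{flux}
|\deg(f,U,y)-\deg(f,U,y')|\leq\#F .
\end{equation}
The degree is constant on each component of $\sigma\setminus f(F)$. Let $z\in f(F)$, and let $x_1,\dots,x_m$ be the points of $F$ over $z$. Choose neighborhoods $O_k$ of $x_k$ with disjoint closures, such that $x_k$ is the only preimage of $z$ in $\overline O_k$. For $z'\in\sigma\setminus\{z\}$ close to $z$,
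$$
\deg(f,U,z')=\deg\Big(f,\,U\setminus\bigcup_k\overline O_k,\,z'\Big)+\sum_k\deg(f,U\cap O_k,z').
$$
The first term is constant near $z$. Since all degrees are non-negative, each term of the sum lies between $0$ and $\deg(f,O_k,z')=i(x_k)=1$. So the degree jumps by at most $m$ at $z$. This proves \eqref{flux}.

Let $U_t=\{\eta>t\}$. If $y\notin f(Z)$, the fiber of $y$ is finite in $\supp\eta$ and consists of points of index $1$. Hence
\begin{equation}\label{layer}
w(y)=Q\int_0^1t^{Q-1}\deg(f,U_t,y)\,dt,
\end{equation}
where the degree is defined for all but finitely many $t$.

Apply \eqref{co} with $h=\chi_Z$. For almost every pair $y,y'\in B\setminus f(Z)$ and $\alpha_{y,y'}$-almost every $\gamma$, we get $\HH^1(Z\cap f^{-1}(\gamma))=0$. Fix such $y,y',\gamma$, and let $F_t=\{\eta=t\}\cap f^{-1}(\gamma)$. Then $F_t\cap Z=\emptyset$ for almost every $t$. The curve $\gamma$ contains an arc from $y$ to $y'$, so \eqref{flux} bounds the difference of the degrees on $U_t$ by $\#F_t$ for almost every $t$. By \eqref{layer} and Eilenberg's inequality \cite[2.10.25]{Fe},
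$$
|w(y)-w(y')|\leq Q\int_0^1t^{Q-1}\,\#F_t\,dt\leq C\int_{f^{-1}(\gamma)}\eta^{Q-1}\,d\HH^1 .
$$
Average this inequality and apply \eqref{co} with $h=\eta^{Q-1}$.
\end{proof}

Fix $y_0\in Y$, and put
$$
R_k=2^{-k}r_0,\qquad B_k=B(y_0,R_k),\qquad w_k=\avint_{B_k}w\,dy .
$$

\begin{lemma}\label{growth}
We have $w_N\leq CN^{Q-1}$ for all $N\geq1$.
\end{lemma}

\begin{proof}
Let $A_l=f^{-1}(B_l\setminus B_{l+1})$ and
$$
b_l=\Big(\int_{A_l\cap\supp\eta}K^{Q-1}\,dx\Big)^{1/Q}.
$$
The sets $A_l$ are disjoint, so $\sum_lb_l^Q<\infty$. By \eqref{Kj} and H\"older's inequality,
$$
R_l^{1-Q}\int_{A_l}(\eta\rho)^{Q-1}\leq Cw_l^{(Q-1)/Q}b_l,
\qquad
R_N^{1-Q}\int_{f^{-1}(B_N)}(\eta\rho)^{Q-1}\leq Cw_N^{(Q-1)/Q}.
$$

Choose an integer $a$ with $2^a\geq3\lambda$. By Lemma~\ref{poinc}, for $k\geq a$,
$$
|w_{k+1}-w_k|\leq CR_k^{1-Q}\int_{f^{-1}(B_{k-a})}(\eta\rho)^{Q-1}.
$$
Sum over $a\leq k<N$, splitting $f^{-1}(B_{k-a})$ into $f^{-1}(B_N)$ and the sets $A_l$ with $k-a\leq l<N$. Since $\sum_{k\leq l+a}R_k^{1-Q}\leq CR_l^{1-Q}$, we obtain
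$$
w_N\leq C+C\sum_{l<N}w_l^{(Q-1)/Q}b_l+Cw_N^{(Q-1)/Q}.
$$
Thus $W_N=1+\max_{l\leq N}w_l$ satisfies $W_N\leq CW_N^{(Q-1)/Q}(1+\sum_{l<N}b_l)$. By H\"older's inequality,
$$
W_N\leq C\Big(1+\sum_{l<N}b_l\Big)^Q\leq CN^{Q-1}.\qedhere
$$
\end{proof}

\subsection*{Step 5. Conclusion}

Suppose that a point $x$ lies on a non-degenerate continuum in $f^{-1}(y_0)$. We show that $f=y_0$ near $x$. For every small ball $B=B(x,r)$, the fiber contains a continuum $E\subset\overline B$ with $\diam E\geq r$. Fix such a ball, and choose $\eta$ equal to $1$ on the ball $CB$ of Lemma~\ref{cap}.

Let $\varphi_k$ be the function on $Y$ that equals $1$ on $B_{k+1}$, vanishes outside $B_k$, and is an affine function of $d(\cdot,y_0)$ in between. Put
$$
u_N=\sum_{k=2}^N\frac{\varphi_k\circ f}{k\log k},
\qquad
g=\sum_{k=2}^\infty\frac{2\rho}{R_k\,k\log k}\,\chi_{f^{-1}(\overline B_k\setminus B_{k+1})}.
$$
Then $g$ is a weak upper gradient of every $u_N$, and at each point at most two of its terms are non-zero. By \eqref{Kj} and Lemma~\ref{growth},
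$$
\int_{CB}\frac{g^Q}{K}\,dx\leq C\sum_{k\geq2}\frac{w_{k-1}}{(k\log k)^Q}\leq C\sum_{k\geq2}\frac1{k(\log k)^Q}<\infty .
$$
Let $q=Qp/(p+1)$. Then $q>Q-1$, because $p>Q-1$. H\"older's inequality gives
$$
\int_{CB}g^q\leq\Big(\int_{CB}\frac{g^Q}K\Big)^{q/Q}\Big(\int_{CB}K^p\Big)^{1-q/Q}<\infty .
$$

On $E$, the function $u_N$ is a constant that tends to infinity with $N$. By Lemma~\ref{cap}, $(u_N)_B\to\infty$. By the Poincar\'e inequality, $\avint_B|u_N-(u_N)_B|$ stays bounded. So $u_N\to\infty$ in measure on $B$. But $u_N$ stays bounded at every point where $f\neq y_0$. Hence $f=y_0$ almost everywhere in $B$, and by continuity everywhere in $B$.

Let $W$ be the component of the interior of $f^{-1}(y_0)$ that contains $x$. The set $\overline W\cap\Omega$ is connected and locally compact, so each of its points lies on a non-degenerate continuum in the fiber. By what we have just proved, each of them is an interior point of the fiber. So $W$ is open and closed in $\Omega$, and $f$ is constant. This is a contradiction.

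Therefore no fiber contains a non-degenerate continuum. By Lemma~\ref{deg}(b), $f$ is open and discrete. The proof of Theorem~\ref{main} is complete.

\section{Proof of Theorem~\ref{BLD}}\label{proofBLD}

A BLD mapping has positive degree at every point, so the conditions are necessary. Conversely, suppose that $f$ satisfies them. Since $X$ is a length space, $f$ is locally $M$-Lipschitz. In particular, it maps null sets to null sets.

\subsection*{Step 1. Preimages of points and of curves}

Let $A\subset\Omega$ be compact. It has arbitrarily fine covers by sets $E_k$ with $\diam E_k<r_k$, where $\sum_kr_k^Q$ stays bounded. Each $f(E_k)$ lies in a ball $B(y_k,Mr_k)$. As in Lemma~\ref{coarea}, along a sequence of such covers we have
\begin{align*}
\#\big(A\cap f^{-1}(y)\big)&\leq\liminf\sum_k\chi_{B(y_k,Mr_k)}(y),\\
\HH^1\big(A\cap f^{-1}(\gamma)\big)&\leq\liminf\int_\gamma\sum_k\chi_{B(y_k,3Mr_k)}\,d\HH^1 .
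\end{align*}
The first inequality shows that almost every fiber is discrete. The second, with \eqref{EB}, shows that $\E_B(\HH^1(A\cap f^{-1}(\gamma)))<\infty$.

Call a rectifiable arc $\sigma\subset Y$ \emph{good} if $f^{-1}(\sigma)$ has finite $\HH^1$-measure in every compact subset of $\Omega$. By \eqref{pencil} with $g=1$, the $\alpha_{y,y'}$-average of $\HH^1(\gamma)$ is at most $Cd(y,y')$. Hence there is $C_0$ such that almost every pair $y,y'$ with $d(y,y')<r_0$ is joined by a good arc of length at most $C_0d(y,y')$. We call such points $y,y'$ \emph{linked}. Let $G$ be the set of $y$ that are linked to almost every point of $B(y,r_0)$. It has full measure in $Y$.

\subsection*{Step 2. The mapping is sense-preserving}

Let $U\Subset\Omega$ be open. For almost every $y$, the fiber of $y$ in $\overline U$ is finite and consists of points of positive index. Since the degree is locally constant, $\deg(f,U,y)\geq0$ for all $y\notin f(\partial U)$.

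Now let $y\in f(U)\setminus f(\partial U)$, and let $V$ be the component of $Y\setminus f(\partial U)$ that contains $y$. The open set $U\cap f^{-1}(V)$ has positive measure, so it contains a point $x$ of positive degree. By additivity and non-negativity,
$$
\deg(f,U,y)=\deg(f,U,f(x))>0 .
$$
So $f$ is sense-preserving. Also, points of positive degree are dense, so the image of every non-empty open set has interior points. Hence $f^{-1}(G)$ is dense in $\Omega$.

\subsection*{Step 3. Counting preimages along a good arc}

Let $\sigma:[0,\ell]\to Y$ be a good arc, parametrized by arclength. A non-degenerate continuum of finite length contains a rectifiable arc, and by \eqref{bld} $f$ is not constant on that arc. So Lemma~\ref{deg}(b) applies to every point of $f^{-1}(\sigma)$.

Let $z\in f^{-1}(\sigma(t))$, and let $O\Subset\Omega$ be a neighborhood of $z$ whose closure contains no other point of this fiber. For $t'$ close to $t$, the subarc $\tau$ between $\sigma(t)$ and $\sigma(t')$ misses $f(\partial O)$. We claim that
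\begin{equation}\label{speed}
d(z,z')\leq M|t-t'|\qquad\text{for all $z'\in O\cap f^{-1}(\sigma(t'))$.}
\end{equation}
The set $T=O\cap f^{-1}(\tau)$ is compact. By Lemma~\ref{deg}(b), the map $f:T\to\tau$ is open and has finite fibers. Whyburn's lifting theorem \cite[Theorem~X.2.1]{Wh} says that, for an open map of a compact metric space onto an arc with totally disconnected fibers, every preimage of an endpoint lies on an arc that is mapped homeomorphically onto the whole arc. So there is such an arc in $T$ from $z'$ to $z$. It is rectifiable because $\sigma$ is good. By \eqref{bld} its length is at most $M|t-t'|$, which proves \eqref{speed}.

For $x\in\Omega$ and $y\in\sigma$, put
$$
N(x,r,y)=\sum_{z\in\overline B(x,r)\cap f^{-1}(y)}i(z).
$$
Suppose that $\overline B(x,r+M\ell)$ is a compact subset of $\Omega$, and let
$$
D(t)=N(x,r+Mt,\sigma(t)),\qquad 0\leq t\leq\ell .
$$
Fix $t$, and choose disjoint neighborhoods $O$ as above for the finitely many preimages $z$ of $\sigma(t)$ in this ball. For $t'$ close to $t$, they contain all the preimages of $\sigma(t')$ in the ball, and the indices of the preimages in $O$ add up to $i(z)$. By \eqref{speed}, $D(t')\geq D(t)$ if $t'>t$, and $D(t')\leq D(t)$ if $t'<t$. This holds near every $t$, so $D$ is non-decreasing.

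With $C_1=MC_0$, we conclude that linked points $y,y'$ satisfy
\begin{equation}\label{mono}
N(x,r,y)\leq N\big(x,\,r+C_1d(y,y'),\,y'\big)<\infty,
\end{equation}
whenever the larger closed ball is a compact subset of $\Omega$.

\subsection*{Step 4. Conclusion}

Let $z\in\Omega$ and let $\delta>0$ be small. Choose $z_1\in B(z,C_1\delta)$ with $f(z_1)\in G\cap B(f(z),\delta)$. Applying \eqref{mono} with $x=z_1$, $r=0$ and $y=f(z_1)$, we see that
\begin{equation}\label{colip}
\text{almost every point of $B(f(z),\delta)$ has a preimage in $B(z,3C_1\delta)$.}
\end{equation}

Fix $x\in\Omega$, a small $r>0$, and a point $y_1\in G$ with $C_1d(y_1,f(x))<r/2$. Suppose that the fiber of $f(x)$ has $m$ distinct points in $B(x,r)$. By \eqref{colip}, applied at each of them, almost every $y$ near $f(x)$ has at least $m$ preimages in $B(x,2r)$. Choose such a point $y$ that is linked to $y_1$. Then \eqref{mono} gives
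$$
m\leq N(x,2r,y)\leq N(x,3r,y_1)<\infty .
$$
The right side does not depend on $m$, so $f$ is discrete. By Lemma~\ref{deg}(b), $f$ is open.

It remains to prove \eqref{bld} for non-rectifiable curves. By \eqref{colip} and compactness, $f(\overline B(z,3C_1\delta))$ contains $B(f(z),\delta)$. Given $x$, apply this to points $z\neq x$ close to $x$, with $\delta=2d(f(x),f(z))$. Since $x$ is isolated in its fiber, we get
$$
d(x,z)\leq6C_1\,d(f(x),f(z))\qquad\text{for all $z$ sufficiently close to $x$.}
$$
Let $\gamma$ be any curve in $\Omega$. By compactness, every partition of its parameter interval has a refinement in which this inequality applies to each pair of consecutive points. Hence $\ell(\gamma)\leq6C_1\ell(f\circ\gamma)$. So if $\gamma$ is not rectifiable, neither is $f\circ\gamma$, and \eqref{bld} holds. The proof of Theorem~\ref{BLD} is complete.

\section{Proof of Theorem~\ref{example}}

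Consider the hyperbolic cusp $(\R/\mathbb Z)\times(1,\infty)$ with the Riemannian metric $t^{-2}(d\theta^2+dt^2)$ and its distance $d_h$. The function $\phi=1/t$ is $1$-Lipschitz for $d_h$. Add a point $*$ at $t=\infty$, and define
$$
d(a,b)=\min\{d_h(a,b),\,\phi(a)+\phi(b)\},\qquad d(a,*)=\phi(a).
$$
This is a metric on an open disc $S$, and away from $*$ it agrees locally with $d_h$.

The space $S$ is linearly locally contractible. Indeed, let $a\in S$, where $\phi(*)=0$. If $r<\phi(a)/4$, then $B(a,r)$ is isometric, for $d_h$, to a convex subset of the hyperbolic plane. Otherwise $B(a,r)\subset B(*,5r)\subset B(a,9r)$, and the middle ball is a disc.

Let $X=S\times(-1,1)^{n-2}$ with the product metric. It is linearly locally contractible as well. Outside the axis $A=\{*\}\times(-1,1)^{n-2}$ it is locally isometric to the Riemannian metric
$$
t^{-2}(d\theta^2+dt^2+t^2|dz|^2).
$$
Hence $\HH^n(X)=2^{n-2}\int_1^\infty t^{-2}\,dt<\infty$.

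Let $\mathcal Z:\R^{n-1}\times\R\to\R^n\setminus\{0\}$ be a Zorich mapping; see \cite[I.3.3]{Ri}. It is quasiregular, and we normalize it so that it has period $1$ in the first variable, $|\mathcal Z(\xi,t)|=e^{-t}$ and $|D\mathcal Z(\xi,t)|\leq Ce^{-t}$. Define
$$
f(\theta,t,z)=\mathcal Z\big((\theta,tz),t\big)\quad\text{on $X\setminus A$},
\qquad f=0\quad\text{on $A$}.
$$
Since $z$ is bounded, the quadratic form $d\theta^2+dt^2+|t\,dz+z\,dt|^2$ is comparable to $d\theta^2+dt^2+t^2|dz|^2$. So $f$ has bounded distortion on $X\setminus A$, and $|Df|\leq Cte^{-t}\leq C$ there. Together with $|f|\leq\phi$, this shows that $f$ is Lipschitz on $X$. As $\HH^n(A)=0$, inequality \eqref{dist} holds with a constant $K$.

Orient $X$ so that $f$ is sense-preserving on $X\setminus A$. Then the degree condition holds for all $y\neq0$. For $y=0$ it is vacuous: $A$ is connected and non-compact, so every open set $U\Subset X$ that meets $A$ has a boundary point on $A$. Thus $f$ is quasiregular, and $f^{-1}(0)=A$ has dimension $n-2$. The proof is complete.

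\end{document}
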